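\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CX}[1]{C^{r,\infty}_{#1}}

\title{Commuting Vector Fields and Regular Poisson Structures\\ in High Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
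The span of a closed manifold is the largest number of pointwise independent vector fields on it, and Milnor's rank is the largest number of such vector fields which commute. We show that, in high codimension and in any fixed finite regularity, commutativity imposes no restriction. On a closed manifold of dimension at least $16(r+1)(k+2)^2$, where $r\geq 2$, every list of $k$ independent vector fields is homotopic to a list of $k$ independent, commuting, $C^r$ vector fields. This determines the $C^r$ rank of all but finitely many spheres. If the Euler characteristic vanishes, then in the same range of dimensions every bivector field of constant rank $k$ is homotopic to a $C^r$ Poisson structure. Both statements are special cases of an existence theorem for foliations whose leaves carry a torsion-free $G$-structure.
\end{abstract}

\section{Introduction}
Let $M$ be a closed, connected, smooth manifold of dimension $n$, and let $X_1,\ldots,X_k$ be vector fields on $M$. Consider the following two conditions:
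\begin{itemize}
\item $X_1(x),\ldots,X_k(x)$ are linearly independent, $\forall x\in M$.
\item $[X_i,X_j]=0$, $\forall 1\leq i,j\leq k$.
\end{itemize}
The largest $k$ for which the first condition can be met is $\spn(M)$. Computing it is a problem in homotopy theory, which Adams \cite{Adams} solved for spheres. The two conditions together say that the vector fields generate a locally free action of $\R^k$, and the largest $k$ for which this is possible is Milnor's \emph{rank} of $M$; see \cite{Lima,Thomas,TW}. We write $\rk_r(M)$ for the rank when the vector fields are required to be $C^r$. Clearly $\rk_r(M)\leq \spn(M)$, and two questions arise:
\begin{enumerate}[(i)]
\item When does $\spn(M)\geq k$ imply $\rk_r(M)\geq k$? In particular, what is the exact rank of $S^n$?
\item Which homotopy classes of lists of independent vector fields contain a commuting list?
\end{enumerate}
We answer both questions, for every $M$, when $n$ is large in terms of $k$ and $r$: every homotopy class contains a commuting list.

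Regular Poisson structures lead to a question of the same kind. There the topological datum is a bivector field $\Pi$ of constant rank, and the differential equation is $[\Pi,\Pi]=0$. In both problems one has a plane field with a structure group $G$, and the equation is a linear condition on the coefficients $c_{i,j}^l$ in $[X_i,X_j]=\sum_l c_{i,j}^lX_l$. Our main result (Theorem \ref{Thm::Main}) is stated for an arbitrary $G$ and covers the two problems at once.

\subsection{Comparison with earlier work}
The classical theorems on the rank concern small codimension, where commutativity is very restrictive. Every closed orientable $3$-manifold has span $3$, but Lima \cite{Lima} showed that $S^3$ has rank $1$, and Rosenberg, Roussarie, and Weil \cite{RRW} showed that only torus bundles over the circle have rank at least $2$. Chatelet and Rosenberg \cite{CR} treated codimension one in higher dimensions. Turiel \cite{Turiel} describes closed manifolds of dimension $4j+2$ with span $4j$ and rank at most $2j+2$. In the other direction, the examples we know in the literature use special features of the manifold, such as a group action or a fibration; see, e.g., the examples of Turiel and Wasserman \cite{TW}, which show that the rank is not additive. We are not aware of an earlier existence theorem which applies to all closed manifolds of a given dimension and span.

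The closest general results concern foliations with no structure on the leaves. Thurston \cite{Thurston} reduced their existence in codimension at least two to the homotopy theory of Haefliger's classifying space, and Tsuboi \cite{Tsuboi} proved the connectivity statement which is needed when the codimension is large in terms of the regularity and the dimension of the leaves. Our range of dimensions is of the same kind as Tsuboi's. However, a foliation with trivial tangent bundle need not come from an action of $\R^k$, and our proof does not use classifying spaces.

For regular Poisson structures, Fernandes and Frejlich \cite{FF} proved an $h$-principle on open manifolds. On closed manifolds the case of rank $2$ follows from Thurston's work, since a $2$-form on a surface is closed. In higher rank one cannot simply choose the foliation first: Bertelson \cite{Bertelson} found foliations which carry a leafwise nondegenerate $2$-form but no leafwise symplectic form.

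\subsection{Some corollaries}\label{Section::Cor}
We begin with consequences of the main result which can be stated without further definitions. Throughout the paper, $k\geq 1$ and $r\geq 2$ are integers, and
\begin{equation*}
n_0(k,r):=16(r+1)(k+2)^2.
\end{equation*}

\begin{cor}\label{Cor::Commute}
Suppose $n\geq n_0(k,r)$. Every list of $k$ continuous, pointwise independent vector fields on $M$ is homotopic, through such lists, to a list of commuting $C^r$ vector fields. In particular, $\rk_r(M)\geq k$ if and only if $\spn(M)\geq k$.
\end{cor}

Let $\rho$ denote the Radon--Hurwitz function: $\rho(2^{4a+b}c)=8a+2^b$ for $c$ odd and $0\leq b\leq 3$.

\begin{cor}\label{Cor::Spheres}
If $n\geq 16(r+1)\big(2\log_2(n+1)+3\big)^2$, then $\rk_r(S^n)=\rho(n+1)-1$.
\end{cor}

The next result should be contrasted with the situation in dimension $3$. It applies, for instance, to hyperbolic manifolds.

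\begin{cor}\label{Cor::ThreeModFour}
Every closed orientable manifold of dimension $n\equiv 3 \pmod 4$, with $n\geq 256(r+1)$, admits a locally free $C^r$ action of $\R^2$.
\end{cor}

\begin{cor}\label{Cor::Poisson}
Suppose $k$ is even, $n\geq n_0(k,r)$, and $\chi(M)=0$. Every continuous bivector field of constant rank $k$ on $M$ is homotopic, through such bivector fields, to a $C^r$ Poisson structure.
\end{cor}

\begin{rmk}
The regularity in these results is finite. On a given manifold our construction yields about $n/(16(k+2)^2)$ derivatives, and we do not prove the corresponding statements for $C^\infty$ vector fields.
\end{rmk}

\section{Function Spaces}\label{Section::Func}
A \emph{frame} on a smooth manifold is a list $X=(X_1,\ldots,X_k)$ of continuous, pointwise independent vector fields. We also view $X(x)$ as an injective linear map from $\R^k$ to the tangent space at $x$. If $\omega$ is an $\R^\ell$-valued $1$-form, then $\omega(X)$ denotes the $\ell\times k$ matrix with columns $\omega(X_1),\ldots,\omega(X_k)$.

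We will push frames forward many times by diffeomorphisms which are only $C^r$. Ordinarily each pushforward would cost a derivative. This is avoided by keeping track of derivatives along the vector fields themselves, a device which appears in the work of Hart \cite{Hart} and Street \cite{Street}. For a word $\gamma=(i_1,\ldots,i_p)$ in $\{1,\ldots,k\}$, write $X^\gamma=X_{i_1}\cdots X_{i_p}$ and $|\gamma|=p$.

\begin{defn}
Let $X$ be a $C^r$ frame. We let $\CX{X}$ be the space of functions $g$ such that $X^\gamma g\in C^r$ for every word $\gamma$, including the empty word. We say $X$ is \emph{regular} if $\CX{X}$ contains every $C^\infty$ function.
\end{defn}

Both notions are local, and $\CX{X}$ is mapped to itself by each $X_i$.

\begin{lemma}\label{Lemma::Regular}
Let $X$ be a regular frame.
\begin{enumerate}[(i)]
\item Any smooth function of finitely many elements of $\CX{X}$ belongs to $\CX{X}$. The coefficients of $X$ in any smooth basis of vector fields belong to $\CX{X}$.
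\item If $h$ is an invertible $k\times k$ matrix with entries in $\CX{X}$, then $Xh$ is regular.
\item If $\Phi$ is a $C^r$ diffeomorphism such that $g\circ\Phi\in \CX{X}$ for every smooth $g$, then $\Phi_*X$ is regular, and $[\Phi_*X_i,\Phi_*X_j]=\Phi_*[X_i,X_j]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part of (i) is the chain rule, and the second follows by applying $X_i$ to coordinate functions. By (i), the vector fields in $Xh$ map $\CX{X}$ to itself, which gives (ii). For (iii), we have $(\Phi_*X)^\gamma g=(X^\gamma(g\circ\Phi))\circ\Phi^{-1}\in C^r$. The identity for the brackets holds because $r\geq 2$.
\end{proof}

\section{The Main Result}\label{Section::Main}
Fix a closed subgroup $G\subseteq \GL_k(\R)$, with Lie algebra $\mathfrak g$. Let $V_k(TM)$ be the bundle of injective linear maps $\R^k\rightarrow T_xM$, on which $G$ acts from the right.

\begin{defn}
A \emph{$G$-field} is a continuous section $\sigma$ of $V_k(TM)/G$. A frame which projects to $\sigma$ is a \emph{representative} of $\sigma$. We say $\sigma$ is \emph{regular} if it has a regular representative near each point.
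\end{defn}

Thus a $G$-field is a $k$-plane field together with a reduction of its structure group to $G$. Let $\mathcal W_G$ be the vector space of bilinear maps $\R^k\times\R^k\rightarrow\R^k$ of the form
\begin{equation*}
(\xi,\xi')\mapsto B(\xi)\xi'-B(\xi')\xi,\qquad B\in \Hom(\R^k,\mathfrak g).
\end{equation*}

\begin{defn}
A $C^1$ frame $X$ is \emph{torsion-free} if $[X_i,X_j]=\sum_l c_{i,j}^lX_l$, where $c(x)=(c_{i,j}^l(x))\in\mathcal W_G$, $\forall x$. A regular $G$-field is torsion-free if its local $C^1$ representatives are.
\end{defn}

The choice of representative does not matter. Indeed, if $h$ is a $G$-valued $C^1$ function, then the coefficients for $Xh$ are $h^{-1}c(h\,\cdot,h\,\cdot)$ plus the element of $\mathcal W_G$ given by $B(\xi)=h^{-1}dh(Xh\xi)$. Regular, torsion-free $G$-fields are preserved by multiplication by positive constants and by the pushforwards in Lemma \ref{Lemma::Regular} (iii).

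\begin{thm}\label{Thm::Main}
Let $M$ be a closed, connected, smooth manifold of dimension $n\geq n_0(k,r)$, with $\chi(M)=0$. Then every $G$-field on $M$ is homotopic to a regular (in particular, $C^r$), torsion-free $G$-field.
\end{thm}

\subsection{Comments on the assumptions}
The manifold $M$ need not be orientable, and nothing is assumed about its fundamental group. The hypothesis $\chi(M)=0$ is used only in Proposition \ref{Prop::Handles}, and it is automatic when $G$ is trivial. Some lower bound on the codimension is necessary, by the results of Lima and Turiel quoted above. We have not tried to optimize $n_0(k,r)$.

\subsection{Outline of the proof}
We never solve the equation $c\in\mathcal W_G$. We start from explicit commuting vector fields, and use only operations which preserve the equation: diffeomorphisms, rescaling, and $C^1$ limits.

In Section \ref{Section::Model} we construct a closed manifold $N$ with a flow, a commuting frame $X^0$, and an $\R^k$-valued $1$-form $\alpha$ with $\alpha(X^0)=I$. The flow expands $X^0$ much faster than any other direction, and contracts only weakly. As a result, \emph{any} $C^r$ frame $X$ with $\alpha(X)=I$ converges to $X^0$ in $C^r$ when it is pushed forward by the flow and rescaled. In Section \ref{Section::Handles} we build $M$ out of handles whose cores are copies of $N$. The $G$-field is then extended over one handle at a time. To cross a handle, it suffices to move the $G$-field by an isotopy so that $\alpha(X)=I$ on the attaching region. This is possible because $\ker\alpha$ is far from integrable. It is done by an explicit formula (Proposition \ref{Prop::Normalize}), after a preliminary isotopy obtained by corrugation (Section \ref{Section::Corrugation}).

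Several ingredients are borrowed. The manifold $N$ is built from the nilmanifold automorphisms of Borel and Smale \cite{Smale}, and the convergence estimate is the one behind the $C^r$ section theorem \cite{HPS}. Corrugation is the method of Nash \cite{Nash} and Gromov \cite{Gromov}. Leaves which wind in the horizontal directions of a nilmanifold so as to approach its central direction appear in Thurston's example in \cite{Sullivan}. The handle decomposition is derived from Asimov's round handles \cite{Asimov}.

\section{Proofs of the Corollaries}
\begin{proof}[Proof of Corollary \ref{Cor::Commute}]
Since $M$ has a nowhere vanishing vector field, $\chi(M)=0$. Apply Theorem \ref{Thm::Main} with $G=\{I\}$. In this case a $G$-field is a frame and $\mathcal W_G=0$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{Cor::Spheres} and \ref{Cor::ThreeModFour}]
By \cite{Adams}, $\spn(S^n)=\rho(n+1)-1\leq 2\log_2(n+1)+1$. If this number is zero there is nothing to prove, and otherwise Corollary \ref{Cor::Commute} applies with $k=\spn(S^n)$. A closed orientable manifold of dimension $n\equiv 3\pmod 4$ has span at least $2$ (see \cite{Thomas}), and $n_0(2,r)=256(r+1)$.
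\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor::Poisson}]
Let $G$ be the group preserving a symplectic form $\varpi$ on $\R^k$. A $G$-field is then a $k$-plane field with a nondegenerate $2$-form, or equivalently a bivector field of rank $k$. Suppose it is regular and torsion-free. The plane field is involutive, and the leafwise differential of the $2$-form, evaluated on $X\xi,X\xi',X\xi''$, is minus the cyclic sum of $\varpi(c(\xi,\xi'),\xi'')$. For $B\in\Hom(\R^k,\mathfrak g)$, the expression $\varpi(B(\xi)\xi',\xi'')$ is symmetric in $\xi',\xi''$, so this cyclic sum vanishes. Thus the $2$-form is leafwise closed, and the bivector field is Poisson.
\end{proof}

\section{The Model}\label{Section::Model}
Set $\T:=\R/2\pi\Z$, $d:=2r+2$, $\ell:=k+2$, and $m:=2\ell$.

\subsection{The manifold $N$ and its flow}
Choose a totally real number field of degree $d$. Its real embeddings identify its ring of integers with a subring $\mathcal O$ of $R:=\R^d$ (with coordinatewise multiplication), and $\mathcal O$ is a lattice in $R$. By Dirichlet's unit theorem, the logarithms of the totally positive units form a lattice in the hyperplane $\{\sum\eta_i=0\}$. The inequalities $-\eta_1/(2r)<\eta_i<0$, $2\leq i\leq d$, define an open cone in this hyperplane. The cone contains $(2r+1,-1,\ldots,-1)$, and so it contains a point of the lattice. Hence there is a unit $\varepsilon=e^{s_0\eta}\in\mathcal O$, with $s_0>0$, $\eta_1=1$, $\eta_i<0$ for $i\geq 2$, and
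\begin{equation}\label{Eqn::kappa}
\kappa:=\max_{i\geq 2}2|\eta_i|<\frac1r.
\end{equation}

Let $\mathcal N:=R^{k\times m}\times R^m\times R^k$, with the group law
\begin{equation*}
(p,q,z)(p',q',z')=(p+p',\,q+q',\,z+z'+pq').
\end{equation*}
The elements with entries in $\mathcal O$ form a cocompact lattice $\Gamma$. Let $N_0$ be the quotient of $(\Gamma\backslash\mathcal N)\times\R$ by the map $(p,q,z,s)\mapsto(\varepsilon p,\varepsilon q,\varepsilon^2z,s-s_0)$. The vector field $\partial_s$ descends to $N_0$, and the real components of
\begin{equation}\label{Eqn::Coframe}
e^{s\eta}dp,\qquad e^{s\eta}dq,\qquad e^{2s\eta}(dz-p\,dq),\qquad ds
\end{equation}
descend to a basis of $1$-forms on $N_0$. Let $\mathsf p$, $\mathsf q$, and $\alpha$ be the parts of the first three forms in \eqref{Eqn::Coframe} which lie in the first factor of $R=\R^d$. They take values in $\R^{k\times m}$, $\R^m$, and $\R^k$, respectively.

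Set $N:=N_0\times\T^\ell$, and let $u$ be the coordinate on $\T^\ell$. Then $N$ is closed, connected, and parallelizable, of dimension $\nu=(2r+2)(2k^2+7k+4)+k+3$. If $n\geq n_0(k,r)$, then
\begin{equation}\label{Eqn::Dimension}
n\geq 4\nu+2,\qquad \nu+1\leq n-k-1.
\end{equation}

Given $n_-,n_+\geq 0$ with $\nu+n_-+n_+=n$, consider $N\times\R^{n_-}\times\R^{n_+}\times\T$, with coordinates $v,w,\theta$ on the last three factors. Let $\psi^t$ be the flow of
\begin{equation}\label{Eqn::ModelField}
\partial_s-\kappa\, v\cdot\partial_v+\kappa\, w\cdot\partial_w+\partial_\theta.
\end{equation}
Let $E_1,\ldots,E_{n+1}$ be the basis of vector fields dual to the components of \eqref{Eqn::Coframe} and of $du,dv,dw,d\theta$, ordered so that $X^0:=(E_1,\ldots,E_k)$ is dual to $\alpha$. The vector fields in $X^0$ are $e^{-2s}$ times coordinate vector fields in $z$, and so they commute. We have $\psi^t_*E_a=e^{\mu_at}E_a$, where
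\begin{equation}\label{Eqn::Rates}
\mu_a=2\ \text{ for }a\leq k,\qquad -\kappa\leq\mu_a\leq 1\ \text{ for }a>k.
\end{equation}
For $\varrho>0$, set
\begin{equation*}
H_\varrho:=\{|v|\leq 1,\ |w|\leq\varrho\},\qquad A_\varrho:=\{|v|=1,\ |w|\leq\varrho\},\qquad O:=\{|v|=1,\ |w|<4\}.
\end{equation*}
The sets $H_\varrho$ and $A_\varrho$ are compact, and $O$ is an $n$-dimensional manifold transverse to the flow. When $n_-=0$, the sets $A_\varrho$ and $O$ are empty.

\begin{defn}\label{Defn::Homog}
A frame (or $G$-field) $X$ is \emph{homogeneous} on an open set if $d\psi^t X(x)=e^{2t}X(\psi^tx)$ whenever the orbit segment from $x$ to $\psi^tx$ lies in that set.
\end{defn}

For example, $X^0$ is homogeneous.

\subsection{Extending a frame across a handle}
\begin{prop}\label{Prop::Extend}
Suppose $n_-\geq 1$, and let $X$ be a regular, torsion-free, homogeneous frame on a neighborhood of $H_1\setminus\{v=0\}$, with $\alpha(X)=I$ on $A_1$. Extend $X$ by setting $X=X^0$ on $\{v=0\}$. Then $X$ is continuous and satisfies $\alpha(X)=I$ on $H_1$, and it is a regular, torsion-free frame on the interior of $H_1$.
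\end{prop}
\begin{proof}
Say a function $g$ has weight $\lambda$ if $g\circ\psi^t=e^{-\lambda t}g$ along orbit segments. Every point of $H_1\setminus\{v=0\}$ is $\psi^to$ for some $o\in A_1$ and $t\geq 0$, and at this point $|v|=e^{-\kappa t}$. Since $A_1$ is compact, a continuous function of positive weight tends to $0$, uniformly on $H_1$, as $v\rightarrow0$.

The coefficient of $E_a$ in $X_i$ has weight $2-\mu_a$. Therefore $\alpha(X)=I$ on $H_1$, and
\begin{equation*}
X_i=E_i+\sum_{a>k}\Delta_i^aE_a,
\end{equation*}
where $\Delta_i^a\in\CX{X}$ has weight at least $1$, by \eqref{Eqn::Rates}. Applying $X_j$ to a function adds $2$ to its weight, and applying $E_b$ adds $\mu_b\geq-\kappa$. Thus, for any word $\gamma$ and any $0\leq j\leq r$, the continuous function $E_{b_1}\cdots E_{b_j}X^\gamma\Delta_i^a$ has weight at least $1-r\kappa$. This is positive by \eqref{Eqn::kappa}.

It follows that $X^\gamma\Delta_i^a$ and its derivatives of order at most $r$ tend to $0$ as $v\rightarrow 0$. Its extension by zero is therefore $C^r$: a coordinate line either lies in $\{v=0\}$ or meets it at most once, and in the second case we apply the mean value theorem. In particular, the extended frame is $C^r$. If $g$ is smooth, then on $\{v\neq0\}$ the function $X^\gamma g$ is a polynomial in the functions $X^{\gamma'}\Delta_i^a$, with smooth coefficients. This polynomial extends to a $C^r$ function. Since $\{v\ne0\}$ is dense, induction on $|\gamma|$ shows that it equals $X^\gamma g$ everywhere. Thus $X$ is regular. Finally, the set where a $C^1$ frame is torsion-free is closed.
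\end{proof}

\subsection{Normalizing a frame}
Fix smooth functions $\chi_1(w),\chi_2(w)$ with values in $[0,1]$, such that $\chi_j=1$ on $\{|w|\leq j\}$ and $\chi_j$ has compact support in $\{|w|<j+1\}$.

\begin{prop}\label{Prop::Normalize}
Let $Y$ be a $C^r$ frame on the manifold $O$ such that $du(Y)$ is injective on $A_2$. There are $C^r$ diffeomorphisms $\phi_\tau:O\rightarrow O$, $\tau\in[0,1]$, with $\phi_0=\mathrm{id}$, such that:
\begin{enumerate}[(i)]
\item $\phi_\tau$ preserves $u,v,w,\theta$, and is the identity outside $A_3$.
\item $\phi_\tau(o)$ is a smooth function of $\tau$, $o$, and $Y(o)$.
\item $\alpha(\phi_{1*}Y)=I$ on $A_1$.
\end{enumerate}
\end{prop}
\begin{proof}
Regard $x\in\R^{k\times m}$ and $y\in\R^m$ as having entries in the first factor of $R$. Right multiplication by $(e^{-s}x,e^{-s}y,0)$ descends to a diffeomorphism $T_{x,y}$ of $N_0$:
\begin{equation*}
T_{x,y}(p,q,z,s)=(p+e^{-s}x,\ q+e^{-s}y,\ z+e^{-s}py,\ s).
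\end{equation*}
Now let $x$ and $y$ be $C^r$ functions on $O$, and let $\phi_\tau$ act on the $N_0$ coordinate of $o$ by $T_{\tau x(o),\tau y(o)}$. Substituting in \eqref{Eqn::Coframe} gives
\begin{equation}\label{Eqn::Pullback}
\phi_1^*\alpha=\alpha+\mathsf p\,y-x\,(\mathsf q+dy-y\,ds).
\end{equation}
No derivative of $x$ occurs in \eqref{Eqn::Pullback}, so we can solve for $x$ algebraically. For a large integer $\lambda$, set
\begin{gather*}
y:=\chi_2(w)\,(\cos\lambda u_1,\sin\lambda u_1,\ldots,\cos\lambda u_\ell,\sin\lambda u_\ell),\\
\mathsf A:=(\alpha+\mathsf p\,y)(Y),\qquad \mathsf B:=(\mathsf q+dy-y\,ds)(Y),\qquad
x:=\chi_1(w)\,(\mathsf A-I)(\mathsf B^\top\mathsf B)^{-1}\mathsf B^\top.
\end{gather*}
On $A_2$ we have $dy(Y)=\lambda\, \mathsf J\,du(Y)$, where $\mathsf J$ is an $m\times\ell$ matrix with orthonormal columns which depends only on $\lambda u$. Thus $\mathsf A=O(1)$ and $\mathsf B=\lambda\,\mathsf J\,du(Y)+O(1)$ on $A_2$, where the bounds are uniform in $\lambda$ and also hold for the first derivatives in the directions of $N_0$. Since $du(Y)$ is injective on the compact set $A_2$, the function $x$ is well defined for large $\lambda$. Moreover, $x$ and its first derivatives in the directions of $N_0$ are $O(1/\lambda)$.

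The map $\phi_\tau$ preserves each copy of $N_0$ obtained by fixing $u,v,w,\theta$. On such a copy $y$ is constant, and $\phi_\tau$ is within $O(1/\lambda)$ of $T_{0,\tau y}$ in $C^1$. The maps $T_{0,\tau y}$ lie in a compact family of diffeomorphisms of $N_0$ which does not depend on $\lambda$. Hence, for large $\lambda$, $\phi_\tau$ is a diffeomorphism of each copy, and so of $O$. Properties (i) and (ii) are clear. By \eqref{Eqn::Pullback}, $(\phi_1^*\alpha)(Y)=\mathsf A-x\mathsf B=I$ on $A_1$, which is (iii).
\end{proof}

\section{Handle Decompositions}\label{Section::Handles}
We call a component of the critical set of a smooth function $F$ \emph{standard} if it has a neighborhood of the form $N\times\{(v,w)\text{ near }0\}$ on which $F=\mathrm{const}-|v|^2+|w|^2$, and its inclusion in the ambient manifold is null-homotopic.

\begin{prop}\label{Prop::Handles}
If $M$ is closed and connected, $\chi(M)=0$, and $n\geq 4\nu+2$, then there is a smooth function on $M$ all of whose critical components are standard.
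\end{prop}

Set $\nu':=2\nu+1$. The next lemma lets us replace a critical circle by two copies of $N$.

\begin{lemma}\label{Lemma::Circle}
There is a smooth function $f(\vartheta,y)$ on $\T\times\R^{\nu'}$, equal to $|y|^2$ outside a compact set, whose critical set consists of two standard components.
\end{lemma}
\begin{proof}
Embed $N$ in $\R^{\nu'}$. The normal bundle is stably trivial and has rank $\nu+1>\dim N$, so it is trivial. Thus $P:=N\times D^{\nu+1}$ embeds in a ball of dimension $\nu'$.

Form a manifold $W$ by attaching $P\times[-1,1]$ to $N\times D^{\nu+2}$ along two disjoint embeddings of $P$ in $N\times S^{\nu+1}$, and smoothing the corners. The embedding of $P\times\{-1\}$ is the identity of $N$ times the inclusion of a disc. The embedding of $P\times\{1\}$ has image in a small ball, and we choose its orientation so that $W$ is orientable. Up to homotopy, $W$ is the cone on $N$ with its vertex identified with a point of its base. Hence $W$ is homotopy equivalent to a circle, and the cores $N\times\{0\}$ of the two pieces are null-homotopic in $W$.

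We claim that $W$ is diffeomorphic to $\T\times D^{\nu'}$. Reading the decomposition backwards, $W$ is obtained from $\partial W$, up to homotopy, by attaching cells of dimension at least $\nu+1\geq3$. So $\partial W$ is connected and $\pi_1(\partial W)\cong\pi_1(W)\cong\Z$. Take an embedded circle in the interior of $W$ which generates $\pi_1(W)$. Since $W$ is orientable, the circle has a tubular neighborhood $\T\times D^{\nu'}$. Let $C$ be the closure of the complement of this neighborhood. Both boundary components of $C$ include into $C$ by isomorphisms on $\pi_1$. Excision in the universal cover shows that the inclusion of $\T\times S^{\nu'-1}$ in $C$ is a homotopy equivalence, and duality gives the same for $\partial W$. Thus $C$ is an $h$-cobordism of dimension at least $6$. The Whitehead group of $\Z$ vanishes, so $C$ is a product by the $s$-cobordism theorem (see \cite{Milnor}). This proves the claim.

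As for ordinary handles, the two pieces of $W$ give a smooth function on $W$ whose critical set consists of the two cores, which has the standard form near them (with $\dim v=0$ and $\dim v=1$), and which has $\partial W$ as a regular maximal level set. Transfer this function to $\T\times D^{\nu'}$. After adding a constant and modifying it in a collar of the boundary, we may extend it by $|y|^2$ without creating critical points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop::Handles}]
Asimov \cite{Asimov} proved that a closed connected manifold of dimension $n\geq4$ with vanishing Euler characteristic can be built by attaching round handles $\T\times D^j\times D^{n-1-j}$ along $\T\times\partial D^j\times D^{n-1-j}$. Hence there is a smooth function $F_0$ on $M$ whose critical set consists of finitely many circles, each with a product neighborhood on which $F_0$ is a constant plus a nondegenerate quadratic form in the $n-1$ normal variables.

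Fix one of the circles. Since $n-1\geq2\nu'-1$, near it we may write $F_0=\mathrm{const}\pm(|y|^2+Q(y'))$, where $y\in\R^{\nu'}$ and $Q$ is nondegenerate. Let $\beta(y')$ be a cutoff function with small support, equal to $1$ near $0$. For $\delta>0$, replace $|y|^2+Q(y')$ by
\begin{equation*}
|y|^2+\beta(y')\big(\delta^2f(\vartheta,y/\delta)-|y|^2\big)+Q(y').
\end{equation*}
The expression multiplying $\beta$ is $O(\delta^2)$ and is supported where $|y|=O(\delta)$. For small $\delta$, the derivative in $y'$ therefore vanishes only at $y'=0$. Near $y'=0$ the new function is $\delta^2f(\vartheta,y/\delta)+Q(y')$, so its critical set consists of two standard components. Doing this at every circle completes the proof.
\end{proof}

\section{Corrugations}\label{Section::Corrugation}
In this section we prove the result which supplies the hypothesis of Proposition \ref{Prop::Normalize}. A \emph{surjection} on a manifold is a continuous $\R^\ell$-valued $1$-form which is surjective at every point. Recall that $\ell=k+2$.

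\begin{prop}\label{Prop::Corrugate}
Let $Y$ be a frame on a manifold $O$ of dimension $n>\ell$. Let $\omega_\tau$, $\tau\in[0,1]$, be a path of surjections which is independent of $\tau$ outside a compact set, and suppose $\omega_0(Y)$ is everywhere injective. Then there exist:
\begin{itemize}
\item a smooth, compactly supported isotopy $\phi_\tau$ of $O$, with $\phi_0=\mathrm{id}$, which stays as close to the identity in $C^0$ as we wish,
\item a path of surjections $\omega'_\tau$, homotopic to the path $\omega_\tau$ with fixed endpoints,
\end{itemize}
such that $\omega_\tau'(\phi_{\tau*}Y)$ is everywhere injective, $\forall\tau\in[0,1]$.
\end{prop}
\begin{proof}
Call a path \emph{elementary} if it has the form $\omega+\tau\, c\,dh$, where:
\begin{itemize}
\item $h$ is a coordinate function on a coordinate ball $V$, and $c:V\rightarrow\R^\ell$ is continuous with compact support.
\item There is an $\ell$-dimensional space $L$ of constant vector fields on $V$, annihilated by $dh$, such that $\omega|_L$ is invertible at every point of $V$.
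\end{itemize}

We first reduce to elementary paths. Fix $\tau_0$ and a point $o$. Since $n>\ell$, there are coordinates $h_1,\ldots,h_n$ near $o$ such that no $dh_i$ vanishes identically on $\ker\omega_{\tau_0}(o)$. Then $\omega_{\tau_0}(o)$ is invertible on some subspace $L_i\subseteq\ker dh_i$. The same holds on a small ball around $o$, for every form which is uniformly close to $\omega_{\tau_0}$. Cover the compact set in the statement by finitely many such balls. If $\tau',\tau''$ are close to $\tau_0$, a partition of unity writes $\omega_{\tau''}-\omega_{\tau'}$ as a sum of a fixed number of small terms $c\,dh_i$. Adding these one at a time joins $\omega_{\tau'}$ to $\omega_{\tau''}$ by elementary paths. The resulting path stays close to $\omega_{\tau_0}$, so it is linearly homotopic to the original path on $[\tau',\tau'']$. By compactness of $[0,1]$, the whole path is homotopic to a concatenation of elementary paths. Treating these in turn and composing the isotopies, it suffices to consider one elementary path.

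Since $V$ is contractible and $\ell=k+2$, there are smooth functions $b,b':V\rightarrow L$ such that
\begin{equation}\label{Eqn::Independent}
\omega(Y_1),\ldots,\omega(Y_k),\ \omega(b),\ \omega(b')\quad\text{are linearly independent on }V.
\end{equation}
Take $\zeta\in C_c^\infty(V)$ equal to $1$ on the support of $c$. For $\Lambda>0$, $\tau\in[0,1]$, and $\vartheta\in\T$, set
\begin{equation*}
b_\vartheta:=b\cos\vartheta+b'\sin\vartheta,\qquad Y_i^{\tau,\vartheta}:=Y_i+\tau\Lambda\zeta\,dh(Y_i)\,b_\vartheta.
\end{equation*}
By \eqref{Eqn::Independent}, $\omega(Y^{\tau,\vartheta})$ is always injective. Also, for $\xi\in\R^k$,
\begin{equation}\label{Eqn::Second}
(\omega+\tau\, c\,dh)(Y^{1,\vartheta}\xi)=\omega(Y\xi)+dh(Y\xi)\big(\Lambda\zeta\,\omega(b_\vartheta)+\tau c\big).
\end{equation}
Using \eqref{Eqn::Independent} and compactness, fix $\Lambda$ so large that, on the support of $c$, the vector $\Lambda\omega(b_\vartheta)+\tau c$ is never in the range of $\omega(Y)$. Then the map \eqref{Eqn::Second} is always injective as well.

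In the coordinates on $V$, define
\begin{equation*}
\phi_\tau:=\mathrm{id}+\frac{\tau\Lambda\zeta}{\lambda}\big(b\sin\lambda h-b'\cos\lambda h\big).
\end{equation*}
This map preserves each affine plane parallel to $L$. Since $h$ is constant on such a plane, the restriction of $\phi_\tau$ to it is within $O(1/\lambda)$ of the identity in $C^1$. Thus, for large $\lambda$, $\phi_\tau$ is a diffeomorphism with compact support in $V$. Furthermore,
\begin{equation*}
\phi_\tau(o)=o+O(1/\lambda),\qquad d\phi_\tau\,Y(o)=Y^{\tau,\lambda h(o)}(o)+O(1/\lambda).
\end{equation*}
By compactness and uniform continuity, $\omega(\phi_{\tau*}Y)$ and $(\omega+\tau\,c\,dh)(\phi_{1*}Y)$ are injective for all $\tau$, once $\lambda$ is large. To finish, first run the isotopy with $\omega$ fixed, and then run the elementary path with $\phi_1$ fixed, reparametrizing so that the isotopy is stationary near the ends of each stage.
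\end{proof}

\section{Proof of the Main Result}
In this section we prove Theorem \ref{Thm::Main}. Let $\sigma$ be the given $G$-field. By \eqref{Eqn::Dimension}, we may take $F$ as in Proposition \ref{Prop::Handles}. Let $N_1,\ldots,N_J$ be its critical components. After a small perturbation which is locally constant near the critical set, we may choose numbers
\begin{equation*}
a_0<F(N_1)<a_1<\cdots<F(N_J)<a_J.
\end{equation*}
Rescale the coordinates near $N_j$ so that they are defined on $\{|v|\leq5,|w|\leq5\}$, and so that on this set
\begin{equation}\label{Eqn::FLocal}
F=F(N_j)+\epsilon_j(|w|^2-|v|^2)\in(a_{j-1},a_j),\qquad\epsilon_j>0.
\end{equation}
A partition of unity gives a smooth vector field $Z$ on $M$, equal to $\partial_s-\kappa\,v\cdot\partial_v+\kappa\,w\cdot\partial_w$ on each of these sets, with $ZF>0$ off the critical set.

We work on $\Mh:=M\times\T$, with the flow $\psi^t$ of $Z+\partial_\theta$. Near $N_j\times\T$ this is the flow of \eqref{Eqn::ModelField}, and we use Definition \ref{Defn::Homog} on all of $\Mh$. \emph{All frames and $G$-fields on subsets of $\Mh$ are understood to be tangent to the slices $M\times\{\theta\}$.} The reason for the extra circle is that the flow is transverse to the slices, so that homogeneous frames correspond to frames on a cross section.

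Let $\hat\sigma$ be the $G$-field on $\Mh$ which equals $\sigma$ on every slice, and set
\begin{equation*}
\Omega_j:=\bigcup_{t\in\R}\psi^t(\{F<a_j\})\subseteq\Mh.
\end{equation*}
These sets are open and invariant, $\Omega_0=\emptyset$, and $\Omega_J=\Mh$. A backward orbit in $\Omega_j\setminus\Omega_{j-1}$ tends to $N_j\times\T$. Therefore $W_j:=\Omega_j\setminus\Omega_{j-1}$ is the union of the orbits which meet $\{v=0\}$ in the coordinates near $N_j\times\T$.

\begin{prop}\label{Prop::Induction}
For $0\leq j\leq J$ there is a regular, torsion-free $G$-field $\sigma_j$ on $\Omega_j$, which is homogeneous outside a compact subset of $\Omega_j$ and is homotopic to $\hat\sigma|_{\Omega_j}$.
\end{prop}

Theorem \ref{Thm::Main} follows by restricting $\sigma_J$ to a slice. We prove Proposition \ref{Prop::Induction} by induction. The case $j=0$ is vacuous, so suppose $\sigma_{j-1}$ is given. Replacing it by $e^{2T}\psi^{-T}_*\sigma_{j-1}$, with $T$ large, we may assume it is homogeneous on $\Omega_{j-1}\cap\{F>a_{j-1}\}$. We use the notation of Section \ref{Section::Model} near $N_j\times\T$.

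\subsection{The handle}
By \eqref{Eqn::FLocal}, an orbit which leaves $\{|v|<5,|w|<5\}$ never returns: it leaves where $F>F(N_j)$, and it could enter only where $F<F(N_j)$. Thus each orbit meets $\{|v|=1,|w|<5\}$ at most once, and the map $(o,t)\mapsto\psi^to$ identifies
\begin{equation*}
\mathcal B:=O\times(-3,\infty)
\end{equation*}
with an open subset of $\Omega_{j-1}$. Since $e^{3\kappa}<5$, we have $\mathcal B\subseteq\{F>a_{j-1}\}$. If $C\subseteq O$ is compact and $t_0>-3$, then $C\times[t_0,\infty)$ is closed in $\Omega_{j-1}$.

Let $\Sigma:=\{F=a_{j-1}\}$. The flow identifies $\Omega_{j-1}\cap\{F\geq a_{j-1}\}$ with $\Sigma\times[0,\infty)$, and $A_4$ is a graph over a compact subset of $\Sigma$. Extend it to the graph of a positive smooth function on $\Sigma$. Let $K$ be the compact set consisting of $\{F\leq a_{j-1}\}$ and the points on or below this graph. Then $K\cap H_\varrho=A_\varrho$ for $\varrho\leq4$. Following each orbit backwards until it first meets $K\cup H_1$ gives a deformation retraction of $\Omega_j$ onto $K\cup H_1$. Consequently, two $G$-fields on $\Omega_j$ are homotopic as soon as their restrictions to $K\cup H_1$ are.

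By the homotopy extension property, $\sigma_{j-1}|_K$ extends to a $G$-field $\sigma'$ on $\Mh$ which is homotopic to $\hat\sigma$. The representatives of $\sigma'$ form a principal $G$-bundle, isomorphic to one pulled back from $M$. The projection $H_4\rightarrow M$ is null-homotopic, because $N_j$ is standard. Hence $\sigma'$ has a representative $X'$ on $H_4$.

The tangent bundle of the slices is trivial over $H_4$, and $H_4$ is homotopy equivalent to the $(\nu+1)$-dimensional manifold $N\times\T$. The space of injective linear maps $\R^k\rightarrow\R^n$ is $(n-k-1)$-connected. By \eqref{Eqn::Dimension},
\begin{equation}\label{Eqn::AllHomotopic}
\text{any two frames on }H_4\text{ are homotopic.}
\end{equation}

If $n_-=0$, then $W_j$ is open and $K\cap H_1=\emptyset$. We let $\sigma_j$ be $\sigma_{j-1}$ on $\Omega_{j-1}$, and the homogeneous extension of $X^0$ on $W_j$. By \eqref{Eqn::AllHomotopic}, this has the required properties. From now on, $n_-\geq1$.

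\subsection{Choosing a representative}
We claim that $X'$ may be chosen to agree on $O$ with a regular, homogeneous representative $X$ of $\sigma_{j-1}$ on $\mathcal B$. Approximate $X'$ on $A_4$ by a smooth frame, and extend this homogeneously to a smooth frame $X''$. Fix a Riemannian metric along $A_4$, and extend it over $\mathcal B$ so that it is invariant under translation in $t$. At each point, let $X$ be the element of the $G$-orbit $\sigma_{j-1}$ which is nearest to $X''$. If the approximation is good enough, then along $O$ this element is unique and depends smoothly on the orbit and the point. By homogeneity the same holds on $\mathcal B$, and $X$ is homogeneous. If $\widetilde X$ is a local regular representative of $\sigma_{j-1}$, then $X=\widetilde Xh$, where $h$ is a smooth function of the point and of $\widetilde X$. So $X$ is regular, by Lemma \ref{Lemma::Regular}. Finally, along $A_4$ the nearest element differs from $X'$ by a $G$-valued function close to the identity. Extending this function to $H_4$ and multiplying $X'$ by it proves the claim.

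On $\mathcal B$ the circle coordinate is $\theta(o)+t$. Thus a homogeneous frame has the form
\begin{equation}\label{Eqn::XandY}
X(o,t)=e^{-2t}\big(Y(o)-d\theta(Y(o))\,\partial_t\big),
\end{equation}
where $Y$ is a frame on the manifold $O$. We call $Y$ the \emph{trace} of $X$. Projection along $\partial_t$ identifies the tangent bundle of the slices, along $O$, with $TO$. The forms $\alpha$ and $du$ vanish on $\partial_t$, so they take the same values on $X|_O$ and on $Y$.

\subsection{The first isotopy}
By \eqref{Eqn::AllHomotopic}, $X'$ is homotopic to $(\partial_{u_1},\ldots,\partial_{u_k})$. Lifting such a homotopy, we obtain a path $g_\tau$ of automorphisms of the tangent bundle of the slices over $H_4$, with $g_0X'=(\partial_{u_1},\ldots,\partial_{u_k})$ and $g_1=\mathrm{id}$. Set
\begin{equation*}
\omega_\tau:=du\circ g_{\tau\chi_2(w)}.
\end{equation*}
Then $\omega_0(X')$ is injective on $H_4$, $\omega_1=du$ on $H_2$, and $\omega_\tau$ is independent of $\tau$ outside $H_3$. Apply Proposition \ref{Prop::Corrugate} to $Y$ and $\omega_\tau|_O$ to obtain $\phi_\tau$ and $\omega_\tau'$, where $\phi_\tau$ changes $\theta$ by less than $1/10$.

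Let $V_\tau$ be the time-dependent vector field which generates $\phi_\tau$. Take a smooth function $\beta(t)$ with values in $[0,1]$, equal to $0$ for $t\leq-5/2$ and to $1$ for $t\geq-2$. The vector field
\begin{equation*}
\beta(t)\big(V_\tau-d\theta(V_\tau)\,\partial_t\big),
\end{equation*}
extended by zero, is tangent to the slices and generates a smooth isotopy $\Phi_\tau$ of $\Omega_{j-1}$. A trajectory which starts in $\{t\geq-3/2\}$ changes $t$ by less than $1/10$. So on this set $\Phi_\tau$ covers $\phi_\tau$ and commutes with translation in $t$. It follows that $\Phi_{\tau*}X$ is homogeneous on $\{t>-1\}$, and its trace is a positive function times $\phi_{\tau*}Y$. In particular, $\omega_\tau'(\Phi_{\tau*}X)$ is injective on $O$.

We replace $\sigma_{j-1}$ and $X$ by their pushforwards under $\Phi_1$, and $Y$ by the new trace. Now \eqref{Eqn::XandY} holds for $t>-1$, and $du(Y)$ is injective on $A_2$.

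\subsection{The second isotopy and the extension}
Let $\phi_\tau$ now denote the diffeomorphisms given by Proposition \ref{Prop::Normalize} for this $Y$. Take a smooth function $\tilde\beta(t)$ with values in $[0,1]$, equal to $0$ for $t\leq-2/3$ and to $1$ for $t\geq-1/3$. Set
\begin{equation*}
\widetilde\Phi_\tau(o,t):=\big(\phi_{\tau\tilde\beta(t)}(o),\,t\big),
\end{equation*}
and extend by the identity. This is an isotopy of $\Omega_{j-1}$ through $C^r$ diffeomorphisms which preserve the slices. By \eqref{Eqn::XandY}, on $\{t>-1\}$ the coefficients of $Y(o)$ are among those of $e^{2t}X(o,t)$, and so they belong to $\CX{X}$. Proposition \ref{Prop::Normalize} (ii) and Lemma \ref{Lemma::Regular} now show that $\widetilde\Phi_{1*}\sigma_{j-1}$ is regular and torsion-free, and that $X^*:=\widetilde\Phi_{1*}X$ is a regular representative of it on $\mathcal B$.

The frame $X^*$ is homogeneous on $\{t>-1/3\}$, which is a neighborhood of $H_1\setminus\{v=0\}$. Its trace is $\phi_{1*}Y$, so $\alpha(X^*)=I$ on $A_1$. By Proposition \ref{Prop::Extend}, $X^*$ extends over $H_1$ by $X^0$.

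Define $\sigma_j$ to be $\widetilde\Phi_{1*}\sigma_{j-1}$ on $\Omega_{j-1}$, and to be represented on $W_j$ by the homogeneous extension of $X^0|_{\{v=0\}}$. Then $\sigma_j$ is homogeneous outside $\{F\leq a_{j-1}\}\cup(C\times[-5/2,-1/3])$, for some compact $C\subseteq O$. It is regular and torsion-free on $\Omega_{j-1}$ and on the interior of $H_1$. By homogeneity, it is also regular and torsion-free on the forward images of the interior of $H_1$, and these cover $W_j$.

\subsection{The homotopy class}
It remains to show that $\sigma_j$ is homotopic to $\sigma'$ on $K\cup H_1$. The two isotopies, run one after the other, give a homotopy on $K$ from $\sigma'$ to $\sigma_j$. On $A_1$ it is represented by a path of frames $X^{(\tau)}$ from $X'$ to $X^*$. Prolong the path $\omega_\tau'$ by keeping it equal to $du$ during the second isotopy. That isotopy preserves $u$ and $A_1$, so $\omega'_\tau(X^{(\tau)})$ is injective on $A_1$ for all $\tau$.

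On $A_1$, the path $\omega'_\tau$ is homotopic with fixed endpoints to $\omega_\tau$, which is defined on all of $H_1$. Hence $\omega_\tau'$ extends over $H_1$ to a path of surjections (on the tangent bundle of the slices) from $\omega_0$ to $du$. The frames on which $\omega'_\tau$ is injective form a fiber bundle over $H_1\times[0,1]$. The frames $X'$ and $X^{(\tau)}$ give a section over $(H_1\times\{0\})\cup(A_1\times[0,1])$, and by the covering homotopy property this section extends to $H_1\times[0,1]$. We conclude that $\sigma'|_{K\cup H_1}$ is homotopic to a $G$-field which equals $\sigma_j$ on $K$, and which is represented on $H_1$ by a frame $X^\dagger$ satisfying
\begin{equation*}
X^\dagger=X^*\text{ on }A_1,\qquad du(X^\dagger)\text{ is injective on }H_1.
\end{equation*}

At each point of $H_1$, consider the set of frames $\Xi$ such that $(1-\tau)\Xi+\tau X^0$ is a frame for every $\tau\in[0,1]$. In the basis $E_a$ this set does not depend on the point, and it is star-shaped about $X^0$, hence contractible. It contains $X^\dagger$, because $du(X^\dagger)$ is injective and $du(X^0)=0$. It contains $X^*$, because $\alpha(X^*)=\alpha(X^0)=I$. Therefore $X^\dagger$ and $X^*$ are homotopic relative to $A_1$. This completes the proof of Proposition \ref{Prop::Induction}, and of Theorem \ref{Thm::Main}. \qed

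\begin{center}
MSC 2020: 57R25 (Primary), 37C85, 57R30, and 53D17 (Secondary)
\end{center}

\end{document}
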